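\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\vs}{\vspace{5pt}}
\newcommand{\n}{\noindent}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Th}{\Theta}
\newcommand{\Si}{\Sigma}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\we}{\wedge}
\newcommand{\ot}{\otimes}
\newcommand{\Kur}{\mathrm{Kur}}
\newcommand{\Km}{\mathrm{Km}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{exa}{Example}
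\newcommand{\bproof}{\n{\it Proof: }}
\newcommand{\eproof}{\quad QED\vs}

\begin{document}

\title{Compact Complex Threefolds\\ with Non-Algebraic Kuranishi Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\small\n{\bf Abstract.} We show that the Kuranishi space of a compact complex
manifold need not be isomorphic to a germ of an algebraic scheme. There are
simply connected examples in every dimension at least 3. More generally, up to
smooth factors, we realize every singularity in a class defined by polynomials
and the modular function $\la$. The manifolds are elliptic bundles modelled on
2-step nilmanifolds. Their deformations remain invariant along the fibers, and
integrability imposes polynomial equations on the periods of the base.\vs

\n{AMS Subject Classification: 32G05; 14B12, 32J17, 32G20, 22E25}
\normalsize

\section{Introduction}

This paper concerns the singularities of local moduli spaces. By Kuranishi's
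theorem \cite{Kur}, the small deformations of a compact complex manifold $X$
are parameterized by a germ of a complex space $\Kur(X)$, whose equations are
convergent power series. We ask whether they can always be replaced by
polynomials.

A germ is called \emph{algebraic} if it is isomorphic to the germ at a closed
point of a scheme of finite type over $\C$. Two germs are \emph{stably
isomorphic} if they become isomorphic when each is multiplied by a suitable
smooth germ. Whitney \cite{Whit} showed that non-algebraic germs exist. His
example has five smooth sheets through a line, with two cross-ratios that are
transcendental functions of one another.

The Kuranishi spaces that have been understood so far are algebraic, at least
up to a smooth factor. If $X$ is projective, and either $K_X$ is ample or
$H^2(X,\co_X)=0$, a Hilbert scheme carries a versal family. For compact
quotients of $SL(2,\C)$, Ghys \cite{Ghys} identified $\Kur(X)$ with a germ of a
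representation variety. McLaughlin, Pedersen, Poon and Salamon \cite{MPPS}
proved that the small deformations of an abelian complex structure on a 2-step
nilmanifold are again invariant, and so are governed by polynomial equations
coming from the structure constants. Their result was extended in
\cite{CFP,Rol}, and by the recent theorem of Hasegawa, Sillari and Tomassini
\cite{HST} it holds for all complex nilmanifolds; see also \cite{Weh}. In the
other direction, Vakil \cite{Vak} proved that every singularity of finite type
over $\Z$ occurs, up to smooth factors, in the deformation space of a
projective surface. We know of no earlier example of a Kuranishi space that is
not algebraic.

The question is answered in \S6:

\vs\n{\bf Theorem}\quad{\it For every $n\ge3$ there is a simply connected
compact complex $n$-fold whose Kuranishi space is stably isomorphic to the germ
at $(x,y,\tau)=(0,0,i)$ of
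\[ xy(x-y)\,(x-\la(\tau)y)\,(x-\la(\tau+i)y)=0.\]
This Kuranishi space is not algebraic, nor is its product with any smooth
germ.}\vs

Here $\la:\HH\to\C\setminus\{0,1\}$ is the modular function on the upper
half-plane. Formally isomorphic germs are isomorphic \cite{Art}, so even the
completed local ring is not that of an algebraic scheme.

The theorem rests on a general existence result, proved in \S5. It concerns
\emph{modular germs}, which are cut out by arbitrary rational polynomials in
some variables $z_j$, by equations $z_j=\la(\tau_j)$, and by certain relations
of degree one in each $\tau_j$. The precise formulation is
Definition~\ref{modular}.

\vs\n{\bf Theorem}\quad{\it For every $n\ge3$, every modular germ is stably
isomorphic to the Kuranishi space of a simply connected compact complex
$n$-fold.}\vs

The guiding idea is that of \cite{MPPS}: one first shows that deformation does
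not destroy invariance, and then reads off the deformation space from the
structure equations. We apply it to the pull-back of a 2-step nilmanifold,
viewed as an elliptic bundle over a product of elliptic curves, to a projective
manifold $S$. The structure equations are polynomial in the periods $\tau_j$ of
the curves, whereas the obstructions to deforming $S$ are polynomial in the
$\la(\tau_j)$. The two algebraic structures are incompatible.

The nilmanifolds are described in \S2, and the persistence of invariance is
proved in \S3. Deformations of principal torus bundles were studied earlier by
H\"ofer \cite{Hof}. The construction of $S$ occupies \S4 and \S5, and borrows
three devices. Equations are encoded by incidences, as in the work of von
Staudt and Mn\"ev \cite{Mnev}. Maps are recorded by blowing up their graphs, as
in \cite{Voi}. The dimension is lowered by taking ample divisors, as in
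\cite{Vak}. We cannot simply quote \cite{Vak}, because we need to control the
periods of $S$ along with its deformation space.

The last section also exhibits a Kuranishi space that is stably isomorphic to
a plane curve singularity, but not to any singularity of a scheme over
$\overline\Q$.

\section{Invariant complex structures}

For $\tau\in\HH$, put $E_\tau=\C/(\Z+\tau\Z)$. This is the double cover of
$\PP^1$ branched at $0,1,\infty,\la(\tau)$. We shall use the facts that $\la$
is a covering map with group $\Gamma(2)/\pm1$, that it is injective on the
imaginary axis, that $\la(i)=\frac12$, and that $\la(\tau)\to0$ as
$\mathrm{Im}\,\tau\to\infty$.

Fix $k\ge2$. For each pair $1\le a<b\le k$, choose a polynomial
\begin{equation}\label{R}
R_{ab}=P_{ab}(\tau_a,\tau_b)+\si\,Q_{ab}(\tau_a,\tau_b),
\end{equation}
where $P_{ab}$ and $Q_{ab}$ have integer coefficients and degree at most one in
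each variable. They are allowed to vanish.

Let $u_j,v_j$ ($1\le j\le k$) be coordinates on $\mathbb{R}^{2k}/\Z^{2k}$. We
convert $P_{ab}$ and $Q_{ab}$ into 2-forms by the linear substitution
\[\begin{array}{ll}
1\mapsto dv_a\we dv_b,\qquad & \tau_a\mapsto-du_a\we dv_b,\\[3pt]
\tau_b\mapsto-dv_a\we du_b,\qquad & \tau_a\tau_b\mapsto du_a\we du_b.
\end{array}\]
Let $c_1$ be the sum of the forms obtained from the $P_{ab}$, and $c_2$ the sum
of those obtained from the $Q_{ab}$. Both are integral, so there is a principal
2-torus bundle $N$ over $\mathbb{R}^{2k}/\Z^{2k}$ with connection forms
satisfying $d\theta_1=c_1$ and $d\theta_2=c_2$. It is a nilmanifold of step at
most 2.

A point $(\si,\tau)\in\HH\times\HH^k$ defines an invariant almost complex
structure on $N$, whose $(1,0)$-forms are spanned by
\[\om^0=\theta_1+\si\theta_2,\qquad \om^j=du_j+\tau_j\,dv_j\quad(1\le j\le k).\]
The forms $\om^1,\dots,\om^k$ are closed, and modulo the ideal they generate,
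\[ d\om^0\equiv\sum_{a<b}R_{ab}\,dv_a\we dv_b.\]
We therefore have

\begin{lemma}\label{integrable} The structure is integrable if and only if all
the $R_{ab}$ vanish at $(\si,\tau)$. In that case $N$ is a holomorphic
principal $E_\si$-bundle over $T_\tau=E_{\tau_1}\times\dots\times E_{\tau_k}$,
with Chern class $(c_1,c_2)$.\end{lemma}

The same calculation has a cohomological form. The image $\epsilon_j$ of
$[dv_j]$ generates $H^1(E_{\tau_j},\co)$, and the image of $[du_j]$ is
$-\tau_j\epsilon_j$. Thus,

\begin{lemma}\label{section} The spaces $H^2(T_\tau,\co)$ form a holomorphic
vector bundle over $\HH\times\HH^k$ with frame $\epsilon_a\epsilon_b$, $a<b$.
The class $c_1+\si c_2$ defines the section
$\sum R_{ab}\,\epsilon_a\epsilon_b$.\end{lemma}

\subsection{The Iwasawa manifold and modular germs}

\begin{exa} Take $k=2$ and $R_{12}=\tau_1-\tau_2+\si(\tau_1\tau_2+1)$. Then
\[c_2+ic_1=(du_1+i\,dv_1)\we(du_2-i\,dv_2),\]
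so $N$ is the Iwasawa manifold, and the structure $\si=\tau_1=\tau_2=i$ is
abelian. Let $w_0,w_1,w_2$ be the images of $\si,\tau_1,\tau_2$ under
$\tau\mapsto(\tau-i)/(\tau+i)$. The equation $R_{12}=0$ becomes
\[w_2=-w_0w_1.\]
Up to normalization, this is the quadratic term of the Kuranishi series found
in \cite[\S6]{MPPS}. For fixed $w_0\ne0$, it ties $E_{\tau_2}$ to $E_{\tau_1}$
by a contraction of the disc. An isogeny would instead give an
automorphism.\end{exa}

We shall combine relations of this kind with algebraic relations among the
$\la(\tau_j)$. Germs are not assumed to be reduced.

\begin{definition}\label{modular} Let $Z\subseteq\C^m$ be defined by
polynomials with rational coefficients, let $2\le k\le m$, and choose
polynomials (\ref{R}). The germ at any point of
\[ W=\{(z,\si,\tau)\in Z\times\HH\times\HH^k:\ z_j=\la(\tau_j)\ \ (j\le k),
\quad R_{ab}=0\ \ (a<b)\}\]
is called a {\em modular germ}.\end{definition}

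From now on $Z$ and $W$ denote germs. As $\la$ is a covering, each $\tau_j$ is
a holomorphic function on $Z$, and $W$ is the subspace of $Z\times\HH$ defined
by the $R_{ab}$.

\section{Deformation theory}

\subsection{Versal families}

Throughout, $A'\to A$ is a surjection of local Artin $\C$-algebras whose kernel
$I$ is annihilated by the maximal ideal. An \emph{extension} of a deformation
over $A$ is a deformation over $A'$, together with an identification of its
restriction to $A$ with the given one. We mark extensions with a prime.

A family $\cX\to B$ of compact complex manifolds over a germ is \emph{versal}
if, for every $A'\to A$ and $b\in B(A)$, every extension of $\cX_b$ is
isomorphic as an extension to $\cX_{b'}$ for some lift $b'\in B(A')$. The same
definition applies to manifolds equipped with a list of submanifolds. If $X$ is
the central fiber of a versal family, then
\begin{equation}\label{hull} B\cong\Kur(X)\times(\C^s,0)\end{equation}
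for some $s$. This holds formally by \cite{Sch}, and then analytically by
\cite{Art}.

We write $\Th$ for the tangent sheaf, and use the following standard facts
\cite{Ser}.

\begin{enumerate}
\item The obstruction to extending a deformation of $X$ lies in
$H^2(\Th_X)\ot I$. When it vanishes, the extensions form a torsor under
$H^1(\Th_X)\ot I$. For a pair $(X,K)$ with $K$ a submanifold, the same is true
of the subsheaf of vector fields tangent to $K$.
\item Given extensions of $X$ and $S$, the obstruction to extending a
deformation of a map $f:X\to S$ lies in $H^1(f^*\Th_S)\ot I$.
\item Given an extension of $X$, the obstruction to extending a deformation of
a submanifold with normal bundle $\nu$ lies in $H^1(\nu)\ot I$. When it
vanishes, the extensions form a torsor under $H^0(\nu)\ot I$.
\end{enumerate}

We call a family \emph{projective} if it carries a line bundle that is ample on
the central fiber. In a projective family, the higher direct images of $\co$
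are free and commute with base change. For Artin bases this is
\cite[Th\'eor\`eme~5.5]{Del}, and the case of a germ follows by considering its
infinitesimal neighborhoods.

The next criterion is due to Horikawa \cite{Hor}.

\begin{lemma}\label{maps} Let $f:X\to S$ be a holomorphic map of compact
manifolds. Suppose that $H^q(\Th_S)\to H^q(f^*\Th_S)$ is surjective for $q=1$
and injective for $q=2$. Given a deformation $f_A:X_A\to S_A$ and an extension
$X'$, there are extensions $S'$ and $f':X'\to S'$.\end{lemma}

\bproof The obstructions to extending $X_A$ and $S_A$ have the same image in
$H^2(f^*\Th_S)\ot I$. The first vanishes, hence so does the second. Choose an
extension $S'$. Altering it by $\xi\in H^1(\Th_S)\ot I$ alters the obstruction
to extending $f_A$ by $f^*\xi$, and a suitable $\xi$ removes it.\eproof

\subsection{Products, blow-ups and divisors}

\begin{lemma}\label{operations} Let all manifolds below be compact, and the
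$M_i$ connected.

{\rm(a)} Suppose that $H^0(\Th_{M_i})=0$ for all $i$, or that
$H^1(\co_{M_i})=0$ for all $i$. Then every extension of $\prod M_{i,A}$ is a
product of extensions.

{\rm(b)} If $K\subset M_1$ is a submanifold, every extension of
$K_A\times M_{2,A}$ inside $M_1'\times M_2'$ has the form $K'\times M_2'$.

{\rm(c)} If $K\subset M$ is a submanifold whose components have codimension at
least $2$, every extension of the blow-up of $M_A$ along $K_A$ is the blow-up
of an extension $(M',K')$.\end{lemma}

\bproof (a) By the K\"unneth formula, Lemma~\ref{maps} applies to each
projection. The resulting map to $\prod M_i'$ is an isomorphism on the closed
fiber, and hence an isomorphism.

(b) Pull-back from $K$ to $K\times M_2$ is injective on $H^1(\nu)$ and
bijective on $H^0(\nu)$. The first property shows that $K_A$ extends, and the
second that its extensions account for all those of $K_A\times M_{2,A}$.

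(c) Let $\beta:Y\to M$ be the blow-up. The cokernel of $\Th_Y\to\beta^*\Th_M$
is the universal quotient bundle on the exceptional divisor. It has direct
image $\nu$ and no higher direct images. So $\Th_Y$ has no higher direct
images, and $\beta_*\Th_Y=\ker(\Th_M\to\nu)$. Blowing up therefore induces
isomorphisms on the groups $H^1$ and $H^2$ that govern extensions.\eproof

\begin{lemma}\label{slice} Let $\cY\to B$ be a versal projective family with
connected central fiber $Y$, and let $2\le d<\dim Y$. There are a
$d$-dimensional submanifold $S\subset Y$ and a versal projective family
$\cS\subset\cY\times\C^s$ over $B\times(\C^s,0)$ with central fiber $S$, such
that
\[H^0(\Th_S)=0,\qquad \pi_1(S)=\pi_1(Y),\]
and restriction from $Y$ to $S$ is injective on $H^2(\Q)$ and on
$H^2(\co)$.\end{lemma}

\bproof By induction, we may suppose that $d=\dim Y-1$. Let $\cL$ be a high
power of a line bundle on $\cY$ that is ample on $Y$, and put $L=\cL|_Y$. Since
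$\dim Y\ge3$, Serre vanishing and duality allow us to assume that
\[H^1(L)=0,\qquad H^2(\Th_Y\ot L^{-1})=0,\]
and that there is a smooth $S\in|L|$ with ample canonical bundle. Then
$H^0(\Th_S)=0$. The assertions on $\pi_1$ and $H^2$ follow from the Lefschetz
theorem and the Hodge decomposition.

Let $B_1$ be the germ at $S$ of the relative Douady space of $\cY\to B$, with
universal family $\cS$. Suppose that $Y'=\cY_{b'}$ and $S_A\subset Y_A$ are
given. The line bundle $\co(S_A)\ot\cL^{-1}$ is trivial on $Y$, so it is the
exponential of a class in $H^1(\co_{Y_A})$. This class lifts to
$H^1(\co_{Y'})$, and therefore $\co(S_A)$ extends. The section defining $S_A$
extends too, as $H^1(L)=0$. Thus $B_1\to B$ is smooth, and
$B_1\cong B\times(\C^s,0)$ over $B$.

The vanishing of $H^2(\Th_Y\ot L^{-1})$ means that Lemma~\ref{maps} applies to
$S\to Y$. So every extension of $S_A$ embeds in an extension of $Y_A$. The
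latter comes from $B$, and hence the former comes from $B_1$.\eproof

\subsection{Elliptic bundles}

Let $\Lambda\subseteq\Z^2$ be a subgroup of finite index. It will equal $\Z^2$
except in \S5.1. For $\si\in\HH$, embed it in $\C$ by $(p,q)\mapsto p+q\si$,
and call the quotient $E_\si^\Lambda$. More generally, if $\si$ is a
holomorphic map from a complex space to $\HH$, the same formula gives an exact
sequence of sheaves
\begin{equation}\label{exp} 0\to\Lambda\to\co\to\cE\to0.\end{equation}
Principal $E_\si^\Lambda$-bundles are classified by $H^1(\cE)$. A class
$c=(c_1,c_2)\in H^2(\Lambda)$ is the Chern class of such a bundle exactly when
$c_1+\si c_2$ vanishes in $H^2(\co)$.

The following result is our counterpart of the invariance theorem of
\cite{MPPS}.

\begin{proposition}\label{bundle} Let $\cS\to B$ be a versal projective family
whose central fiber $S$ is connected and has $H^0(\Th_S)=0$. Let $\Psi:X\to S$
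be a principal $E_{\si_0}^\Lambda$-bundle with Chern class $c$. Let
\[B_c\subseteq B\times(\HH,\si_0)\]
be the zero space of the section $c_1+\si c_2$ of the vector bundle with fibers
$H^2(\cS_b,\co)$. Then $\Kur(X)$ is stably isomorphic to
$B_c$.\end{proposition}

\bproof By (\ref{exp}), there is a principal bundle with class $c$ over the
pull-back of $\cS$ to $B_c$. Let $\xi_1,\dots,\xi_h$ be a frame for the bundle
with fibers $H^1(\cS_b,\co)$. Twisting by the image of $\sum t_i\xi_i$ in
$H^1(\cE)$ gives a family $\cX$ of principal bundles over $B_c\times\C^h$.
After a translation of $t$, its central fiber is $X$. By (\ref{hull}), it
suffices to prove that $\cX$ is versal.

Let $X'$ be an extension of the fiber over an $A$-valued point $(b,\si,t)$. We
have $\Psi_*\co_X=\co_S$ and $R^1\Psi_*\co_X\cong\co_S$, so the Leray spectral
sequence yields the exact sequence
\[0\to H^1(\Th_S)\to H^1(\Psi^*\Th_S)\to H^0(\Th_S)\to H^2(\Th_S)\to
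H^2(\Psi^*\Th_S).\]
Since $H^0(\Th_S)=0$, Lemma~\ref{maps} provides an extension $X'\to S'$ of the
projection. By versality, $S'=\cS_{b'}$ for some lift $b'$ of $b$.

Now $X'\to S'$ is a smooth family of curves of genus one, whose first homology
is the constant local system $\Lambda$. The half-plane $\HH$ is a fine moduli
space for elliptic curves with marked homology, over arbitrary complex spaces
\cite{Gro}. The relative Jacobian therefore has a period $\si':S'\to\HH$, which
lies in $H^0(\co_{S'})=A'$ and lifts $\si$. Consequently $X'$ is again a
principal bundle, with fiber $E_{\si'}^\Lambda$ and Chern class $c$. By
(\ref{exp}), the class $c_1+\si'c_2$ vanishes in $H^2(\co_{S'})$. In other
words, $(b',\si')\in B_c(A')$.

Choose any lift $t'$ of $t$. Then $X'$ and $\cX_{(b',\si',t')}$ are principal
bundles over $S'$ that are identified over $A$. The kernel of
$\cE_{S'}\to\cE_{S_A}$ is $\co_S\ot I$, so as extensions they differ by a class
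in $H^1(\co_S)\ot I$. Changing $t'$ by an element of $I^h$ removes this
class.\eproof

\section{Configurations in a product of lines}

Fix data as in Definition~\ref{modular}. In this section we realize $Z$, up to
a smooth factor, as the base of a versal family of configurations in which the
curves $E_{\tau_j}$ appear.

\subsection{Elementary equations}

\begin{lemma}\label{staudt} Let $Z$ be the germ at a point $p\in\C^m$ of a
scheme defined by rational polynomials. There is a germ in some
$\C^m\times\C^l$, projecting isomorphically onto $Z$, that is defined by
equations
\begin{equation}\label{elem} x_a+x_b=1,\qquad x_ax_b=x_c,\end{equation}
with distinct indices in each equation.\end{lemma}

\bproof Begin with $(\C^m,p)$, and adjoin variables that are determined by
equations (\ref{elem}) as holomorphic functions of the previous ones. From $u$
we obtain $1-u$, and by repetition a copy of $u$. Copies serve to keep indices
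distinct. From $u,v$ we obtain $uv$, and also $v/u$ if $u(p)\ne0$.

Three new variables with pairwise sums 1 are all equal to $\frac12$. This
yields in turn the constants $\frac14,2,-1,1,0$, and then the functions
$u\pm1$. The sum $u+v$ is $u(1+v/u)$ if $u(p)\ne0$, and otherwise it is
computed as $(u+1)+(v-1)$. So every polynomial with integer coefficients is
obtained. Finally, an equation $u=v$ is imposed in the form
$(1-u)+v=1$.\eproof

For the elliptic curves we use Huff's model \cite{Huff}, namely the curve of
bidegree $(2,2)$ in $\PP^1\times\PP^1$ given by
\begin{equation}\label{huff} C_t:\qquad y(x^2-1)=t\,x(y^2-1),\qquad t^2\ne0,1.
\end{equation}
With $u=xy$, it becomes $x^2(u+t)=u(tu+1)$. The function $-tu$ thus presents
it birationally as the double cover branched at $0,1,\infty,t^2$. Its
arithmetic genus is 1, so it is smooth. Locally in $t$, the family $C_t$ is
isomorphic to the family $E_\tau$ with $\la(\tau)=t^2$.

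We now modify $Z$ in three steps. First, for each $j\le k$, adjoin a variable
$t_j$ with $t_j^2=z_j$, and two variables giving a point of $C_{t_j}$. At the
base point, take both coordinates of this point outside $\{0,\infty,\pm1\}$.
Second, apply Lemma~\ref{staudt}. Third, adjoin at least three free variables,
with values outside $\{0,\pm1\}$ at the base point.

The outcome is a germ $Z^+\subset\C^r$ defined by equations (\ref{elem}). It is
isomorphic over $Z$ to the product of $Z$ with a smooth germ, and $r$ may be
taken as large as we please.

\subsection{A versal configuration}

Let $\Pi=(\PP^1)^r$, with coordinates $x_1,\dots,x_r$, and consider the grid
\[G=\{0,\infty,1,-1\}^r\subset\Pi.\]
For $z\in Z^+$, let $\Si_z$ be the blow-up of $\Pi$ at $G\cup\{z\}$. We equip
it with the strict transforms of

\begin{enumerate}
\item[(i)] the lines through points of $G$ on which only one coordinate varies;
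\item[(ii)] the curves on which $x_a=x_b$ or $x_a=-x_b$, and all other
coordinates vanish;
\item[(iii)] the hypersurfaces given by the equations (\ref{elem}) of $Z^+$;
\item[(iv)] for each $j\le k$, the hypersurface
$C_{t_j(z)}\times(\PP^1)^{r-2}$, formed with the pair of coordinates adjoined
for $j$.
\end{enumerate}

All of these are smooth and connected. The point $z$ lies on the hypersurfaces,
and the free variables keep it off the curves. The points of the grid on $C_t$
are the eight points of $\{0,\infty\}^2\cup\{\pm1\}^2$, whatever the value of
$t$. We therefore have a family of manifolds with submanifolds over $Z^+$.

Write $\Si$ for the central fiber, and $V_j\subset\Si$ for the submanifolds of
type (iv). Each $V_j$ maps onto $E_{\tau_j}$, and does so in the family. A
vector field on a product of curves is a sum of vector fields on the factors.
It follows, on requiring it to vanish at the points of the grid, that
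\begin{equation}\label{nofields} H^0(\Th_\Si)=0,\qquad H^0(\Th_{V_j})=0.
\end{equation}

\begin{proposition}\label{config} The family $\Si_z$, with the submanifolds
{\rm(i)--(iv)}, is versal. This remains true if some of the submanifolds are
listed more than once.\end{proposition}

\bproof Take an extension of the fiber over $z\in Z^+(A)$. By
Lemma~\ref{operations}(c) and the vanishing of $H^1(\Th_\Pi)$, the ambient
space $\Si'$ is the blow-up of the constant family $\Pi$ along $A'$-valued
points $z'$ and $g'$, $g\in G$.

Let $K'$ be the extension of a curve of type (i) or (ii). A coordinate that is
constant on its closed fiber is constant on $K'$, since $H^0(\co_{K'})=A'$. The
remaining coordinates map $K'$ isomorphically onto $\PP^1$. The curve meets the
relevant exceptional divisors transversally, so its image in $\Pi$ contains the
corresponding points $g'$.

The curves (i) now show that the $a$th coordinate of $g'$ depends only on the
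$a$th coordinate of $g$. Apply automorphisms of the factors, equal to the
identity over $A$, to make the four resulting points of the $a$th factor equal
to $0,\infty,1,\mu_a$. Here $\mu_a$ lifts $-1$. The curve $x_a=x_b$ becomes the
graph of a projectivity fixing $0,\infty,1$, whence $\mu_a=\mu_b$. The curve
$x_a=-x_b$ becomes the graph of a projectivity that fixes $0,\infty$ and
exchanges $1$ with $\mu_a$. So $\mu_a^2=1$, and $\mu_a=-1$. Hence the grid is
constant, and so are the images of the curves. Each $K'$ agrees with the strict
transform of its image away from the exceptional divisors, and by flatness it
agrees everywhere.

Next let $K'$ be the extension of a hypersurface. As $H^1(\co_\Si)=0$, a line
bundle on $\Si'$ is determined by its restriction to $\Si$. So $K'$ is defined
by a form over $A'$ of the original multidegree, which vanishes at $z'$ and at
the original points of $G$. Vanishing at the latter points is a system of
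linear equations with coefficients in $\C$, which we solve.

A form of degree $(1,1)$ vanishing at $(0,1)$, $(1,0)$, $(\infty,\infty)$ is a
multiple of $x_a+x_b-1$. The surface $x_ax_b=x_c$ contains six points of
$\{0,\infty\}^3$. A form of degree $(1,1,1)$ vanishing there is a combination
of $x_ax_b$ and $x_c$, and the point $(1,1,1)$ fixes the ratio. Thus the
equations (iii) are unchanged. They vanish at $z'$, so $z'\in Z^+(A')$.

The eight points of the grid on $C_t$ are the transverse intersection of the
two $(2,2)$-curves defined by $y(x^2-1)$ and $x(y^2-1)$. Since
$H^1(\co(-2,-2))=0$, the Koszul complex shows that these two forms span all the
$(2,2)$-forms vanishing there. An extension of $V_j$ is therefore given by
(\ref{huff}) with some $t'\in A'$. At $z'$ this equation holds both for $t'$
and for $t_j(z')$, and $x(y^2-1)$ is a unit. Hence $t'=t_j(z')$.

Every submanifold in the extension is thus the one prescribed by $z'$, which
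proves both assertions.\eproof

\section{Realization of modular germs}

We can now assemble the manifolds. Let $N\to T$ be the complex nilmanifold that
Lemma~\ref{integrable} attaches to the base point of $W$.

\begin{theorem}\label{main} Let $W$ be a modular germ, and $n\ge3$. There are a
projective manifold $S$ of dimension $n-1$ and a holomorphic map $f:S\to T$
such that the Kuranishi space of the $n$-fold $X=f^*N$ is stably isomorphic to
$W$.\end{theorem}

\bproof Take $r\ge n$. Let $D$ be a curve of genus 2, with one marked point for
each submanifold in (i)--(iv), these points being distinct. Put
\[M=\Si\times V_1\times\dots\times V_k\times D.\]
To a submanifold $K\subset\Si$ of type (i), (ii) or (iii), with marked point
$d$, we associate
\[K\times V_1\times\dots\times V_k\times\{d\}\subset M.\]
To $V_j$, with marked point $d$, we associate
\[\{(x,y_1,\dots,y_k,d)\in M:\ x=y_j\}.\]
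These centers are smooth, disjoint, and of codimension at least 2. Let $Y$ be
the blow-up of $M$ along their union. Varying $z$ and the pointed curve $D$, we
obtain a projective family $\cY\to B$. Its base is the product of $Z^+$ with
the smooth deformation space of the pointed curve.

We claim that $\cY$ is versal. By Lemma~\ref{operations}(c), an extension is
the blow-up of some $M'$ along extensions of the centers. By (\ref{nofields})
and Lemma~\ref{operations}(a),
\[M'=\Si'\times V_1'\times\dots\times V_k'\times D'.\]
Each center is compact and connected, so its extension projects to a single
$A'$-valued point of $D'$. By Lemma~\ref{operations}(b), it then comes from an
extension of $K$ in $\Si'$, or from an extension in $\Si'\times V_j'$ of the
graph of $V_j\to\Si$. The latter is the graph of an embedding $V_j'\to\Si'$.
These data amount to an extension of the pointed curve and an extension of the
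configuration. The claim follows from Proposition~\ref{config}.

Apply Lemma~\ref{slice} with $d=n-1$. We get a versal projective family $\cS$
over $Z\times(\C^s,0)$, for some $s$, with $H^0(\Th_S)=0$. The maps
$V_j\to E_{\tau_j}$ induce a map $f$ from $\cS$ to the family of tori $T_\tau$.

The surjection $Y\to T$ is injective on $H^2(\co)$, so the same is true of
$f^*:H^2(\co_T)\to H^2(\co_S)$. In the family, $f^*$ is thus a map of vector
bundles that is injective at the base point, and so it is the inclusion of a
subbundle. By Lemma~\ref{section}, the zero space of $f^*(c_1+\si c_2)$ is
defined by the $R_{ab}$. It is therefore $W\times(\C^s,0)$, and
Proposition~\ref{bundle} completes the proof.\eproof

\subsection{Simply connected manifolds}

The classes $c_1,c_2$ are invariant under $-1$, and this allows us to replace
the tori by Kummer surfaces.

\begin{theorem}\label{simply} For every $n\ge3$, every modular germ is stably
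isomorphic to the Kuranishi space of a simply connected compact complex
$n$-fold, which is a principal elliptic bundle over a projective
manifold.\end{theorem}

\bproof Increase $k$ by 2, adjoining two free variables to $Z$ and the single
relation $\si-\tau_{k+1}=0$ for the new pair. This multiplies $W$ by a smooth
germ, and ensures that $c_1$ and $c_2$ are linearly independent.

Let $\Km_{ab}$ be the Kummer surface of $E_{\tau_a}\times E_{\tau_b}$. For a
point $(e_1,e_2)$ of this product with $2e_2\ne0$, the formula
\begin{equation}\label{fiber}\zeta\mapsto\pm(\zeta+e_1,e_2)\end{equation}
embeds $E_{\tau_a}$ in $\Km_{ab}$ as a fiber of an elliptic fibration. Choose
one such embedding, and a similar one of $E_{\tau_b}$. Composition gives maps
$V_a\to\Km_{ab}$ and $V_b\to\Km_{ab}$. Now set
\[M=\Si\times\prod_{a<b}\Km_{ab}\times\PP^1.\]
Consider the submanifolds (i)--(iii) of $\Si$, the 16 exceptional curves of
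each $\Km_{ab}$, and the graphs of the two maps in each $\Si\times\Km_{ab}$.
Multiply each of them by the remaining factors other than $\PP^1$, and place
the results over distinct points of $\PP^1$. Let $Y$ be the blow-up of $M$
along these centers. It is simply connected. Varying $z$, the parameters in
(\ref{fiber}) and the points of $\PP^1$ gives a projective family over the
product of $Z^+$ with a smooth germ.

We check that this family is versal. Every factor of $M$ has $H^1(\co)=0$, so
Lemma~\ref{operations} again reduces an extension to extensions of the factors
and of the listed submanifolds. The extended graphs project isomorphically onto
extensions $V_j'\subset\Si'$. By Proposition~\ref{config}, all the data in
$\Si'$ come from a point $z'\in Z^+(A')$. The direct image of $\co$ under
$V_j'\to C_{t_j(z')}$ is $\co$, so each map $V_j'\to\Km_{ab}'$ factors through
an embedding of $C_{t_j(z')}$.

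Thus 18 curves extend to $\Km_{ab}'$, and their classes are orthogonal to its
period. By the local Torelli theorem, the universal deformation space of a K3
surface is a germ of the period quadric. The 18 classes span a non-degenerate
lattice of rank 18, so they cut out a smooth surface in this quadric. The
Kummer family has periods $(1:\tau_a:\tau_b:\tau_a\tau_b)$, and maps
isomorphically onto the germ of this surface. Hence $\Km_{ab}'$ is the Kummer
surface with some parameters $\tau_a',\tau_b'$ lifting $\tau_a,\tau_b$.

The image of (\ref{fiber}) has trivial normal bundle, so all its extensions
arise by varying $e_2$. It follows that $C_{t_a(z')}$ is identified with
$E_{\tau_a'}$, compatibly with the markings of homology. Therefore
$\la(\tau_a')=z_a'$, and the embedding again has the form (\ref{fiber}). The
same holds for $b$, and versality is proved.

The blow-up of $E_{\tau_a}\times E_{\tau_b}$ at its 2-torsion points maps both
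to this product and to $\Km_{ab}$. Both maps are isomorphisms on $H^2(\co)$,
and the second is an isomorphism on $H^2(\Q)$. A positive multiple of
$(c_1,c_2)$ therefore determines a pair of integral classes on
$\prod\Km_{ab}$. By Lemma~\ref{section}, the components of the associated
section of the bundle $\bigoplus H^2(\Km_{ab},\co)$ are unit multiples of the
$R_{ab}$.

Take $S\subset Y$ of dimension $n-1$ as in Lemma~\ref{slice}, and let $c$ be
the pull-back of this pair. As in Theorem~\ref{main}, $B_c$ is the product of
$W$ with a smooth germ. Since $S$ is simply connected, $c$ is a homomorphism
$\pi_2(S)\to\Z^2$. Its two components are independent, so its image $\Lambda$
has finite index. By (\ref{exp}) there is a principal $E_\si^\Lambda$-bundle
$X$ with class $c\in H^2(S,\Lambda)$. The homotopy sequence shows that
$\pi_1(X)=1$, and Proposition~\ref{bundle} applies to $X$.\eproof

\section{Non-algebraic Kuranishi spaces}

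It remains to choose the germ. Take $k=3$, and define $Z\subset\C^5$ by
\[ z_3=\tfrac12,\qquad xy(x-y)(x-z_1y)(x-z_2y)=0.\]
Put
\[R_{12}=\tau_2-\tau_1-\si,\qquad R_{13}=\si-\tau_3,\qquad R_{23}=0,\]
and take the base point with $x=y=0$, $\si=\tau_1=\tau_3=i$ and $\tau_2=2i$.
The equations force $\si=\tau_3=i$ and $\tau_2=\tau_1+i$. Writing
\[\Phi_{\alpha,\beta}=xy(x-y)(x-\alpha y)(x-\beta y),\]
we find that the modular germ is
\begin{equation}\label{W0}
W_0=\{(x,y,\tau):\ \Phi_{\la(\tau),\,\la(\tau+i)}=0\}\quad\mbox{at }(0,0,i).
\end{equation}
Its five sheets have distinct tangent planes, since $\la(i)\ne\la(2i)$.

\begin{lemma}\label{indep} The functions $\la(\tau)$ and $\la(\tau+i)$ are
algebraically independent over $\C$.\end{lemma}

\bproof Suppose that a non-zero polynomial $F$ satisfies
$F(\la(\tau),\la(\tau+i))=0$ on an open set, and so on all of $\HH$. As $\la$
has no zeros, we may assume that $F(0,\cdot)\ne0$. Let $\rho\in\Q$ lie in the
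$\Gamma(2)$-orbit of $\infty$. When $\tau$ tends vertically to $\rho$, we have
$\la(\tau)\to0$, and so $F(0,\la(\rho+i))=0$. Such $\rho$ are dense in
$\mathbb{R}$, so the numbers $\la(\rho+i)$ form an infinite set. This is a
contradiction.\eproof

The next argument is a form of Whitney's \cite{Whit} that allows for a smooth
factor.

\begin{proposition}\label{whitney} For no $s\ge0$ is $W_0\times(\C^s,0)$
algebraic.\end{proposition}

\bproof Suppose that it is the germ of an affine scheme $U$ at $p$. Near $p$
the singular locus is $\{x=y=0\}$. After replacing $U$ by a Zariski
neighborhood of $p$, we may assume that the whole singular locus has dimension
$s+1$.

Let $\Omega\subset U\times\C^2$ consist of the triples $(q,\alpha,\beta)$ for
which $0,1,\alpha,\beta$ are distinct and
\[\co_{U,q}/\mathfrak{m}_q^6\ \cong\
\C[x,y,w_0,\dots,w_s]\big/\big((\Phi_{\alpha,\beta})+(x,y,w_0,\dots,w_s)^6\big).\]
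This set is constructible, by Chevalley's theorem. The algebra on the right
determines the quintic up to a linear change of variables, and hence its five
roots up to a projectivity. So there are only finitely many $(\alpha,\beta)$
for each $q$. Moreover $q$ must be singular. Therefore $\dim\Omega\le s+1$.

On the other hand, $\Omega$ contains the graph $\Delta$ of the map
\[q\mapsto\big(\la(\tau(q)),\ \la(\tau(q)+i)\big)\]
on the singular locus near $p$. This graph is a connected complex manifold of
dimension $s+1$. Its Zariski closure $\overline\Delta$ is thus irreducible of
dimension $s+1$, and $\Delta$ contains an open subset of $\overline\Delta$ in
the usual topology. The form $d\alpha\we d\beta$ vanishes on $\Delta$, and so
on the regular part of $\overline\Delta$. Hence $\overline\Delta\to\C^2$ is not
dominant, contrary to Lemma~\ref{indep}.\eproof

Combining Theorem~\ref{simply} with Proposition~\ref{whitney} gives the first
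theorem of the Introduction:

\begin{theorem}\label{nonalg} For every $n\ge3$ there is a simply connected
compact complex $n$-fold $X$ such that $\Kur(X)$ is stably isomorphic to
(\ref{W0}). None of the germs $\Kur(X)\times(\C^s,0)$, $s\ge0$, is
algebraic.\end{theorem}

On a nilmanifold, the invariant tensors form a finite-dimensional model for
deformation theory. Nothing of the sort exists for these manifolds.

\begin{corollary} For $X$ as in Theorem~\ref{nonalg}, the differential graded
Lie algebra $A^{0,*}(X,\Th_X)$ is not quasi-isomorphic to one that is
finite-dimensional in degree~1.\end{corollary}

\bproof The Maurer--Cartan equation of such a model would define an algebraic
germ, mapping smoothly to the deformation functor of the model. That functor is
invariant under quasi-isomorphism \cite{Man}. As in (\ref{hull}), the germ
would be the product of $\Kur(X)$ with a smooth germ.\eproof

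\subsection{A final example}

\begin{exa}\label{arith} Take $k=3$, define $Z$ by
\[z_1=z_2,\qquad z_3=\tfrac12,\qquad xy(x-y)(x-z_1y)=0,\]
and put $R_{12}=\tau_1\tau_2-\si$, $R_{13}=\si-\tau_3$, $R_{23}=0$. Choose the
base point with $x=y=0$, $\si=\tau_3=i$ and $\tau_1=\tau_2=e^{\pi i/4}$. The
equations fix all the periods, and the modular germ is the plane curve
\[xy(x-y)(x-\kappa y)=0,\qquad\kappa=\la(e^{\pi i/4}).\]
Schneider's theorem \cite{Schn} asserts that $j(\tau)$ is transcendental when
$\tau$ is algebraic of degree greater than 2. As $j$ is a rational function of
$\la$ over $\Q$, the number $\kappa$ is transcendental.

Suppose that the product of this curve with a smooth germ were the germ, at a
complex point, of a scheme of finite type over $\overline\Q$. At every nearby
singular point, the tangent cone would consist of four hyperplanes with
cross-ratio $\kappa$. But the $\overline\Q$-points of the singular locus are
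dense in the usual topology, and at such a point the cross-ratio is algebraic.
So no such scheme exists.\end{exa}

From Theorem~\ref{simply} and these examples we conclude that, for simply
connected compact complex threefolds and up to smooth factors:

\begin{enumerate}
\item Every germ of a scheme of finite type over $\Q$, at any complex point, is
a Kuranishi space. One adjoins two free variables and takes $R_{12}=0$.
\item Some Kuranishi spaces are algebraic but come from no scheme over
$\overline\Q$, by Example~\ref{arith}. They lie outside the class realized in
\cite{Vak}.
\item Some Kuranishi spaces are not algebraic at all.
\end{enumerate}

The manifolds of Theorem~\ref{nonalg} are not K\"ahler, since their elliptic
fibers are homologous to zero. Our method does not decide whether the Kuranishi
space of a compact K\"ahler manifold is always algebraic, and we have not
treated complex surfaces.

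\end{document}
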